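# Two-dimensional knapsack via a single cross

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof that weighted two-dimensional geometric knapsack without rotations has a polynomial-time (17/9+ε)-approximation. We draw one horizontal and one vertical strip across an optimal packing and add three inequalities. This gives the ratio 15/8+ε. One further section improves it to 5/3+ε. The best previous ratio was 13/7+ε.

## 1. Introduction

In *two-dimensional geometric knapsack* (2DK) we are given a square and $n$ rectangular items. Item $i$ has width $w(i)$, height $h(i)$ and profit $p(i)$, all positive and written in binary. The goal is to pack a subset of maximum profit into the square, axis-parallel, without overlaps and without rotations.

**Previous results.** Jansen and Zhang [4] gave a $(2+\varepsilon)$-approximation. The main theorem of Ingala's thesis [1], obtained with Gálvez, Grandoni, Heydrich, Khan and Wiese [2], is a polynomial-time $(17/9+\varepsilon)$-approximation. For unit profits they obtain $558/325+\varepsilon\approx1.717$.

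Their proof for general profits starts from the corridor decomposition of [7]. It processes the corridors in seven ways, converts them into containers, reinserts the small items, and handles large items by an iterated shifting argument. It also needs a PTAS for "L-packings", based on a recursive rounding procedure.

Kar, Khan and Wiese [3], in a paper that develops the corridor and container framework further, recently simplified this result and improved the ratio to $13/7+\varepsilon$. In pseudo-polynomial time, $4/3+\varepsilon$ is known [6].

**What is new.** Our main contribution is a short proof of the following theorem. It implies the theorem of [1, 2], since $15/8<17/9$.

> **Theorem 1.** For every fixed $\varepsilon>0$, 2DK with arbitrary profits has a deterministic polynomial-time $(15/8+\varepsilon)$-approximation.

The proof occupies Sections 2–4. It uses no corridors, no container lemmas, and no separate treatment of small or medium items. It rests on two observations.

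- L-packings need not consist of items longer than half the knapsack, as they do in [1, 2]. Any items stabbed by a T-shape form an L-packing.
- A greedy colouring replaces the recursive rounding of L-packings. This also lowers the exponent of $n$ in that step from $O(\varepsilon^{-1/\varepsilon})$ to $O(1/\varepsilon)$.

The only outside result used is the 2007 resource augmentation algorithm of Jansen and Solis-Oba [5], in its original form. The appendix proves that result too, so the paper is self-contained.

Section 5 is not needed for Theorem 1. It shows that the same method beats the best previous polynomial-time ratios, both for general and for unit profits.

> **Theorem 2.** The ratio in Theorem 1 can be improved to $5/3+\varepsilon$.

**Borrowed ideas.** L-packings, their dynamic program, deleting a strip, and dropping one of four stacks all occur in the $16/9$-approximation for unit profits in [1, 2]. The grid through the most profitable items in Section 5 also comes from [1, 2]. Our colouring is the standard polychromatic colouring of points with respect to quadrants; see [10] for this subject.

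## 2. Preliminaries

Scale the knapsack to the unit square, and discard items that do not fit in it. Items are open rectangles. Fix an integer $k\ge10$ and put $\varepsilon=1/k$. Constants in $O(\varepsilon)$ are absolute. To *guess* means to try all possibilities and keep the best result.

Call a set of items *loose* in a $W\times H$ box if it can be packed into a box of size $(1-\varepsilon)W\times H$ or of size $W\times(1-\varepsilon)H$.

> **Resource augmentation [5].** For fixed $\varepsilon$ there is a polynomial-time algorithm that, given items and a box, finds a packing in the box of profit at least $(1-O(\varepsilon))\,p(S)$ for every set $S$ that is loose in the box.

The algorithm in [5] packs a $(1-\varepsilon)$ fraction of the optimum for a $1\times1$ box into a $1\times(1+\varepsilon)$ box. The form above follows by rescaling the axes and running it once in each direction.

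## 3. L-packings

Let $X=\{x_1,x_2,\dots\}$ and $Y=\{y_1,y_2,\dots\}$ be disjoint sets of items. Sort $X$ by nonincreasing width and $Y$ by nonincreasing height, breaking ties by input order. Put
$$a_i=h(x_1)+\dots+h(x_i),\qquad b_j=w(y_1)+\dots+w(y_j).$$
Call $(X,Y)$ an *L-pair* if all $a_i,b_j\le1$ and
$$a_i+h(y_j)\le1\quad\text{or}\quad b_j+w(x_i)\le1\qquad\text{for all }i,j.\tag{L}$$
Under this condition, $X$ can be stacked upwards from the bottom right corner, and $Y$ rightwards from the top left corner, without overlap. The *thickness* of the pair is the largest of the numbers $a_i,b_j$.

**Lemma 3 (a T gives an L).** *Suppose that in some packing a vertical line meets every item of $X$, and a horizontal line meets every item of $Y$. If $X$ lies entirely on one side of the horizontal line, or $Y$ lies entirely on one side of the vertical line, then $(X,Y)$ is an L-pair.*

*Proof.* The two lines show that all $a_i,b_j\le1$. By symmetry, assume that $X$ lies below the horizontal line. Fix $i,j$. Let $x$ be the topmost of $x_1,\dots,x_i$, and let $t\ge a_i$ be the level of its top side.

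If one of $y_1,\dots,y_j$ lies entirely above level $t$, then $a_i+h(y_j)\le1$, because $y_j$ is the shortest of them. Otherwise a horizontal line just below level $t$ meets $x$ and all of $y_1,\dots,y_j$. Then $b_j+w(x_i)\le b_j+w(x)\le1$. ∎

To search for L-pairs efficiently, we round the sums $a_i$. Let $U$ be the set of all numbers $\sigma+zg/n$, where $\sigma$ is a sum of fewer than $k$ input heights, $g$ is an input height, and $z\in\{0,\dots,n^2\}$. Then $0\in U$ and $|U|=n^{O(k)}$. Define $V$ in the same way from the widths.

**Lemma 4 (rounding).** *We can delete items of total profit at most $\varepsilon\,p(X)$ from $X$, and give each kept item $x_i$ a level $a_i'\in U$ with $a_i'\le a_i$, so that $a_i'$ exceeds the level of the previous kept item (or $0$, for the first) by at least $h(x_i)$.*

*Proof.* Colour $x_1,x_2,\dots$ in order with $k$ colours. The *record* of a colour is the greatest height given that colour so far, initially $0$. Each item receives a colour whose record is lowest. Delete the least profitable of the $k$ colour classes.

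Fix a kept item $x_i$. Among $x_1,\dots,x_i$, let $s_i$ be the total kept height, and let $g_i$ be the greatest deleted height ($0$ if there is none).

Up to step $i$, the deleted colour has record at most $g_i$. So during these steps, a colour whose record exceeds $g_i$ is never chosen again. Hence fewer than $k$ of $x_1,\dots,x_i$ are taller than $g_i$. Their total height $\sigma$ satisfies $\sigma\le s_i\le\sigma+(n-1)g_i$. We can therefore choose $a_i'=\sigma+zg_i/n\in U$ with
$$s_i+\frac{i-1}{n}\,g_i\ \le\ a_i'\ \le\ s_i+\frac in\,g_i .$$
Then $h(x_i)\le a_i'\le s_i+g_i\le a_i$. If $x_l$ is the previous kept item, then $l\le i-1$ and $g_l\le g_i$, so $a_i'-a_l'\ge s_i-s_l=h(x_i)$. ∎

In the next lemma, Theorem 1 needs only the case $\theta=1$.

**Lemma 5 (algorithm).** *Given items and $\theta\in(0,1]$, we can find with $n^{O(k)}$ arithmetic operations a packing that avoids the square $(\theta,1)^2$ and has the following property. Its profit is at least $(1-\varepsilon)\,p(X\cup Y)$ for every L-pair $(X,Y)$ of thickness at most $\theta$ in which all items of $X$ have width at least $\varepsilon$.*

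*Proof.* At most $k$ items of $Y$ have width at least $\varepsilon$. Guess them. Put all other input items of width at least $\varepsilon$ in a *horizontal list*, sorted by nonincreasing width. Put the remaining items, including the guessed ones, in a *vertical list*, sorted by nonincreasing height. The lists are disjoint and contain $X$ and $Y$ respectively.

A *state* consists of a position in each list and numbers $a\in U$, $b\in V$. These describe the free box $[b,1]\times[a,1]$. We start at the beginning of both lists with $a=b=0$. A move reads the next item of one list, and either skips it or places it in the bottom left corner of the free box.

- A horizontal item $x$ may be placed if $w(x)\le1-b$. We must then raise $a$ to some $a'\in U$ with $a+h(x)\le a'\le\theta$.
- A vertical item $y$ may be placed if $h(y)\le1-a$. We must then raise $b$ to some $b'\in V$ with $b+w(y)\le b'\le\theta$.

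Every sequence of moves gives a packing that avoids $(\theta,1)^2$. A most profitable sequence is a longest path in an acyclic graph of size $n^{O(k)}$.

Apply Lemma 4 to $X$, and symmetrically to $Y$. We show that some sequence places all kept items, using the levels $a_i'$ and $b_j'$. The invariant is that all unplaced kept items of $X$ have width at most $1-b$, and all those of $Y$ have height at most $1-a$.

Let $x_i,y_j$ be the next kept items. If $a_i+h(y_j)\le1$, place $x_i$ and raise $a$ to $a_i'$. The invariant survives because $a_i'\le a_i$ and $y_j$ is the tallest kept item left in $Y$. Otherwise, by (L), we can place $y_j$ in the same way. Once one set is exhausted, the invariant lets us place the rest of the other. ∎

## 4. Proof of Theorem 1

**The algorithm** returns the best of the following packings.

- **(a)** Run resource augmentation on the whole square.
- **(b)** Run Lemma 5 with $\theta=1$.
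- **(c)** For each item $i$, put $i$ in the bottom left corner. Run resource augmentation on the other items, either in the $1\times(1-h(i))$ box above $i$ or in the $(1-w(i))\times1$ box to its right. Try both.

Let $A$ be the resulting profit. For the analysis, scale the profits so that the optimum is $1$. Write $\alpha\gtrsim\beta$ for $\alpha\ge\beta-O(\varepsilon)$.

**The cross.** Take an optimal packing and cut the square into $k$ open vertical strips of width $\varepsilon$. Each item has two vertical sides. So for some strip, the items with a vertical side inside it have total profit at most $2\varepsilon$. Fix this strip and discard those items. Choose a horizontal strip in the same way.

For each of the two strips, every remaining item either misses it or crosses it completely. Partition these items as follows:

| | misses the vertical strip | crosses the vertical strip |
|---|---|---|
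| **misses the horizontal strip** | $R$ | $X$ |
| **crosses the horizontal strip** | $Y$ | $M$ |

An item of $M$ contains the intersection of the strips, so $|M|\le1$. Put $r=p(R)$, $\ell=p(X\cup Y)$ and $m=p(M)$. Then $r+\ell+m\gtrsim1$.

**Packing (a).** Each of $R\cup X$ and $R\cup Y$ misses a strip. Closing up that strip shows that the set is loose in the square. Hence
$$2A\gtrsim2r+\ell.\tag1$$

**Packing (b).** Split $X$ into the items above and below the horizontal strip. Split $Y$ into the items left and right of the vertical strip. By Lemma 3, applied to the centre lines of the strips,
$$(X_{\rm above},\,Y\cup M),\quad(X_{\rm below},\,Y\cup M),\quad(X\cup M,\,Y_{\rm left}),\quad(X\cup M,\,Y_{\rm right})$$
are L-pairs. Lemma 5 applies to each, since the items of $X\cup M$ have width at least $\varepsilon$. Every item of $X\cup Y$ occurs in three of the pairs, and $M$ occurs in all four. Hence
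$$4A\gtrsim3\ell+4m.\tag2$$

**Packing (c).** Suppose that $M=\{i\}$. Every item of $R$ misses the full-width band occupied by $i$, or the full-height band occupied by $i$.

The items of the first kind also miss the vertical strip, so they are loose in a $1\times(1-h(i))$ box. The items of the second kind also miss the horizontal strip, so they are loose in a $(1-w(i))\times1$ box. Hence
$$2A\gtrsim r+2m.\tag3$$
If $M$ is empty, (3) follows from (1).

**Conclusion.** Adding (1), (2) and (3) with weights $7$, $3$ and $2$ gives
$$30A\gtrsim16(r+\ell+m)\gtrsim16.$$
So $A\ge8/15-O(\varepsilon)$. Taking $k$ large enough proves Theorem 1. ∎

## 5. Improving the ratio to 5/3

Adding (1) and (2) with weights $3$ and $1$ gives
$$A\gtrsim\frac35-\frac m5.\tag4$$
So the only obstacle to the ratio $5/3$ is a profitable item at the centre of the cross. To overcome it we use resource augmentation in several boxes at once.

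**Proposition 6.** *For fixed $\varepsilon$ and $c$ there is a polynomial-time algorithm that, given items and a box, finds a packing in the box with the following property. Its profit is at least $(1-3\varepsilon)\,p(S)$ for every set $S$ that can be distributed over at most $c$ disjoint sub-boxes, each holding a single item or a loose set. The sub-boxes are not part of the input.*

This is a standard consequence of the container method [2, 5], and it is proved in the appendix. We also use the classical shelf bound [9].

> **Shelf bound.** Items of width at most $w$, height at most $h$ and total area $\alpha$ fit into a box of any width $W>w$ and of height $h+\alpha/(W-w)$.

To see this, fill shelves from left to right in order of nonincreasing height. Every shelf but the last is filled to width more than $W-w$, by items at least as tall as the next shelf. So the shelves after the first have total height at most $\alpha/(W-w)$.

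**Proof of Theorem 2.** Add two candidates to the algorithm.

- **(d)** Run Lemma 5 with $\theta=1/10$ on the items that have a side longer than $1/2$. Fill $[1/10,1]^2$ by resource augmentation on the other items.
- **(e)** Run Proposition 6 with a sufficiently large $c=c(\varepsilon)$.

Call an item of the optimal packing *heavy* if its profit exceeds $\varepsilon$, and *light* otherwise. Let $\kappa$ be the total profit of the heavy items.

*Case 1: the heavy items have total area at most $19/20$.* Among the $k^2$ possible crosses, at least $k^2/20$ have a central square that is not contained in a heavy item. The discarded profit averages at most $4\varepsilon$ over all crosses, so one of these crosses discards at most $80\varepsilon$. For this cross $m\le\varepsilon$, and (4) gives $A\gtrsim3/5$.

*Case 2: otherwise.* Now the light items have total area less than $1/20$.

**Packing (d).** If a light item contains the centre of the square, discard it. Let $X$ and $Y$ be the remaining light items of width, respectively height, greater than $1/2$. By the area bound, $X$ has total height at most $1/10$ and $Y$ has total width at most $1/10$.

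Apply Lemma 3 to the centre lines of the square, as in the proof of (2). It gives an L-pair of thickness at most $1/10$ and profit at least $\frac34p(X\cup Y)$.

The other remaining light items have both sides at most $1/2$. By the shelf bound they fit in width $\frac9{10}$ and height $\frac12+\frac{1/20}{2/5}=\frac58$. So they are loose in $[1/10,1]^2$. Hence
$$A\gtrsim\tfrac34(1-\kappa).\tag5$$

**Packing (e).** Start again from the optimal packing. For some $\lambda\in\{\varepsilon^{5^j}:0\le j<k\}$, the items with profit in $(\lambda^5,\lambda]$ have total profit at most $\varepsilon$. Discard them. Let $K$ be the set of items with profit above $\lambda$. Then $|K|\le1/\lambda$ and $p(K)\ge\kappa$.

The lines along the sides of the items of $K$ cut the square into at most $3/\lambda$ rows and at most $3/\lambda$ columns. Subdivide every row and every column into $k$ equal parts. The resulting grid has at most $9/\lambda^4$ interior vertices. Discard the items outside $K$ that contain a vertex, at a cost of at most $9\lambda\le9\varepsilon$.

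Every remaining item outside $K$ misses all horizontal grid lines or misses all vertical ones. By symmetry, assume that the items of the first kind carry at least half of the remaining profit outside $K$. Keep only these items and $K$.

In each row, choose the one of its $k$ parts whose items outside $K$ have least profit, and discard those items. This costs at most $\varepsilon$ in total. The items of $K$ span every row they meet, so they cut each row into boxes, and the contents of each box are now loose. There are $O(1/\lambda^2)$ boxes, a number bounded in terms of $\varepsilon$. Hence
$$A\gtrsim p(K)+\tfrac12\bigl(1-p(K)\bigr)\ge\tfrac12(1+\kappa).\tag6$$

Adding (5) and (6) with weights $2$ and $3$ gives $5A\gtrsim3$. ∎

## Appendix. A proof of resource augmentation

We prove Proposition 6. Its case $c=1$ gives the result quoted in Section 2. The techniques are standard [2, 5, 8].

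A *pile* is a set of items together with parameters $w$ and $h$. These are an input width and an input height that bound the widths and heights of its items. A pile occupies a rectangle of one of the following sizes, or of the corresponding sizes with the axes exchanged:

- a *stack*: $w\times\sum_ih(i)$;
- *shelves*: $(z+1)w\times\bigl(h+\sum_iw(i)h(i)/(zw)\bigr)$, for a positive integer parameter $z$.

The items fit in the second rectangle by the shelf bound. We may assume $z\le n$, since otherwise they fit there side by side, as a stack. Once the parameters are fixed, one side of a pile is constant and the other is an affine function of the indicator vector of its items.

Proposition 6 follows by applying Lemma 8 to each loose sub-box, and then Lemma 7.

**Lemma 7.** *For fixed $C$, we can find in polynomial time a packing of profit at least $(1-\varepsilon)\,p(S)$ for every set $S$ that can be packed in the box as at most $C$ piles.*

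*Proof.* Guess the kind and parameters of each pile. For each pair of piles, guess which one lies left of or below the other. Guess the $Ck$ most profitable items of $S$ and their piles, and exclude all other items more profitable than the cheapest of these. (If $|S|\le Ck$, guess all of $S$; then nothing is lost below.)

Solve the linear program that maximizes profit over the positions of the piles and over fractional assignments of the remaining items. Each item is distributed over the piles whose parameters admit it and one option "unused". Containment in the box and the guessed separations are linear constraints. For the right guess, the optimum is at least $p(S)$.

Now freeze the rectangles of the piles. Apart from nonnegativity, there remain at most $C$ capacity constraints and one equation per item. At an optimal vertex, the number of positive variables therefore exceeds the number of items by at most $C$. So at most $C$ items are split. Dropping them costs at most $C\cdot p(S)/(Ck)=\varepsilon\,p(S)$. ∎

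**Lemma 8.** *If $S$ is loose in a box, then a subset of profit at least $(1-2\varepsilon)\,p(S)$ can be packed there as a number of piles bounded in terms of $\varepsilon$.*

*Proof.* Put $\delta=\varepsilon/3$. After scaling and possibly exchanging the axes, $p(S)=1$, the set $S$ is packed in the unit square, and the box contains $[0,1+3\delta]\times[0,1]$.

We use thresholds $\mu<\lambda$. Below, *bounded* means bounded in terms of $\varepsilon$ and $\lambda$. We take $\mu=\mu(\varepsilon,\lambda)$ so small that the bounded multiples of $\mu$ arising below are less than $\delta$.

Starting at $\lambda=\varepsilon$ and repeatedly replacing $\lambda$ by $\mu$ gives $2k$ disjoint intervals $(\mu,\lambda]$, which depend only on $\varepsilon$. For one of them, the items whose profit or longer side lies in the interval have total profit at most $\varepsilon$. Fix this interval and discard those items.

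Call an item *valuable* if its profit exceeds $\lambda$. There are at most $1/\lambda$ such items, and each will form its own pile. Every other item has profit at most $\mu$. Call it *wide* if its width exceeds $\lambda$, *tall* if it is not wide and its height exceeds $\lambda$, and *small* otherwise. Small items have both sides at most $\mu$. Set them aside.

*Step 1: round the widths.* Stretch the packing horizontally by the factor $1+\delta$. Each wide item gains more than $\delta\lambda$ in width. So it contains a rectangle of the same height, and of at least its true width, whose vertical sides lie at multiples of $\gamma=\delta\lambda/2$. Replace the item by this rectangle. Restore all other items to their true widths. The occupied area has grown by at most $\delta$.

*Step 2: separate wide from tall.* Draw vertical lines at the multiples of $\gamma$ and along the sides of valuable items. They cut $[0,1+\delta]\times[0,1]$ into boundedly many columns. Wide and valuable items span every column they meet, and cut it into gaps. Call a gap of height greater than $\lambda$ a *well*. There are boundedly many wells.

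Draw horizontal lines along the tops and bottoms of wells and valuable items. They cut the region outside the wells and valuable items into boundedly many rectangles, called *bays*. Slice tall items along the vertical lines and wide items along the horizontal lines. Every tall slice lies in a well, and every wide slice lies in a bay.

*Step 3: round the heights.* Line up the tall items by nonincreasing height. Their total width is at most $1/\lambda$. Cut this line into groups of width $\delta$, the last possibly narrower. Round each height up to the greatest height in its group.

Move the first group into a new $\delta\times1$ well on the right. Slice every later group into the places vacated by the preceding group. The occupied area grows by at most $\delta$. Discard the boundedly many items that straddle two groups.

*Step 4: form stacks.* A vertical line through a well meets fewer than $1/\lambda$ slices, so it sees one of boundedly many lists of rounded heights. Cut each well into vertical strips at the sides of all slices. Push the slices down, and put strips with equal lists next to each other. The slices now exactly tile boundedly many rectangles, each as high as the slices in it.

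For each rounded height, lay the unsliced items of that height consecutively across the corresponding rectangles, which have exactly the right total width. Discard the boundedly many items that get cut. Each rectangle now holds a stack.

Treat the bays in the same way with the axes exchanged, using that the widths of wide items are multiples of $\gamma$ and exceed $\lambda$. The items discarded in Steps 3 and 4 have total profit at most a bounded multiple of $\mu$, which is less than $\varepsilon$.

*Step 5: add the small items.* Let $\alpha$ be their total area. The rectangles from Step 4 and the valuable items cover area at most $1-\alpha+2\delta$. So area at least $\alpha+\delta$ is free in $[0,1+3\delta]\times[0,1]$. Extending all their sides cuts the free region into boundedly many rectangular cells.

Let $w,h\le\mu$ be the greatest width and height of a small item. In a $u\times v$ cell with $u,v\ge2\mu$, shelves with $z=\lfloor u/w\rfloor-1$ hold any small items of total area up to
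$$zw(v-h)\ge(u-2\mu)(v-\mu).$$
Every other cell has area $O(\mu)$. Fill the cells greedily, one after another. As long as items remain, each cell wastes area $O(\mu)$, so the total waste is less than $\delta$. Hence all small items are packed. ∎
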